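\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\sF}{{\cal F}}
\newcommand{\sK}{{\cal K}}
\newcommand{\sA}{{\cal A}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bA}{{\bf AC}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Hv}{Heavy}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{center}
{\Large\bf Level Sets of Automorphic Fourier Series:\\[3pt]
Generic Level Sets and the Area Threshold}\\
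\vspace{\baselineskip}
(Claude. Autonomous unpublished manuscript)\\
\vspace{1.5\baselineskip}
{\bf ABSTRACT}
\end{center}
The normalized coefficients $c(n)$ of a holomorphic or Maass cusp form define
continuous non-differentiable functions
$F(x)=\sum_{n\ge1}c(n)n^{-1/2-H}e^{2\pi inx}$, $0<H<1$. This paper determines
the size of their generic level sets, graphs and images, whenever $H(1-H)$
differs from the Laplace eigenvalue of the form. That condition always holds in
weight at least $2$ and for eigenvalues above $\frac14$. The real part of $F$
has a local time, almost every nonempty level set has Hausdorff dimension
$1-H$, and the graph has Hausdorff dimension $2-H$. The plane curve traced by
$F$ has dimension $\min(2,1/H)$, and it has positive area if and only if
$H<\frac12$. Consequently the additive twists $L(\sigma,a/q)$ have a limiting
density in $\CC$ for $\frac12<\sigma<1$, and a singular limit law from the edge
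$\sigma=1$ of the critical strip onward. The method also covers theta series.
It rests on a duality between the exponents $H$ and $1-H$.

\section{Introduction}

Let $f$ be a holomorphic modular form of weight
$k\in\{\frac12,1,\frac32,\dots\}$, or a Maass cusp form of weight $0$, for a
subgroup of finite index in the modular group. A multiplier of finite order is
allowed. After rescaling we may suppose that $f$ has period $1$. With
$e(x)=e^{2\pi ix}$ and $z=x+iy$, we write, in the two cases,
$$
f(z)=c_0+\sum_{n\ge1}c(n)n^{\frac{k-1}2}e(nz),\qquad
f(z)=\sqrt y\sum_{n\ne0}c(n)K_{it}(2\pi|n|y)e(nx),
$$
and we assume that $c(n)\ne0$ for some $n\ge1$. The Laplace eigenvalue of $f$
is $\lambda=\frac k2(1-\frac k2)$ in the first case and $\lambda=\frac14+t^2$ in
the second. Put $\kappa=0$ if $f$ is a cusp form and $\kappa=\frac k2$
otherwise. For $\kappa<H<1$ the series
\begin{equation}\label{defF}
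F(x):=\sum_{n=1}^{\infty}\frac{c(n)}{n^{1/2+H}}\,e(nx)
\end{equation}
is the Fourier series of a continuous function.

These functions form one of the classical families of non-differentiable
functions. The theta function gives the Riemann series
$\sum n^{-\beta}e(n^2x)$, studied by Hardy \cite{Ha} and Jaffard \cite{Ja}.
For the regularity of the general case see Chamizo \cite{Ch} and Miller and
Schmid \cite{MS}. For cusp forms, the values of $F$ at rational points are
additively twisted $L$-values. The box dimension of the graph of $\re F$ was
found to be $2-H$ by Chamizo and C\'ordoba \cite{CC} for the Riemann series,
and by Chamizo \cite{Ch} for holomorphic forms. The Hausdorff dimensions of the
graph and of the image are recorded as unknown, already for the Riemann series,
in \cite{Ec} and \cite{LLZ}. We approach them through the level sets.

\begin{defi}{\em
For $|\zeta|=1$ put $F_\zeta:=\re(\zeta F)$. Its {\em level set} at height $y$ is
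$L(y):=\{x\in[0,1]:F_\zeta(x)=y\}$. The {\em occupation measure} $\nu_Y$ of a
function $Y:[0,1]\to\RR^d$ is the image of Lebesgue measure under $Y$. Its
density, if there is one, is the {\em local time} of $Y$. The exponent $H$ is
{\em admissible} if
\begin{equation}\label{adm}
\kappa<H<1\qquad\mbox{and}\qquad H(1-H)\ne\lambda .
\end{equation}}
\end{defi}

Every $H\in(0,1)$ is admissible for a holomorphic cusp form of weight $k\ge2$,
and for a Maass cusp form with $\lambda>\frac14$.

Lagarias and Maddock \cite{LM} distinguished two ways of choosing a generic
level set. An {\em ordinate generic} level set is $L(y)$ with $y$ drawn
uniformly from the range. An {\em abscissa generic} level set is the one passing
through a uniformly drawn point $x$. For the Takagi function, which has the
borderline exponent $H=1$, the first is finite (\cite{Bu}, \cite{LM}) and the
second is uncountable \cite{LM}. The two samplings are thus mutually singular.
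The basic question for any function of this kind is whether that happens, and
how large the generic level sets are.

\subsection{Generic level sets: Results}

For the series (\ref{defF}) the two samplings are compatible, and for cusp
forms they have the same null sets.

\begin{theorem}\label{thLT}{\em (Local times)}
Let $H$ be admissible and $|\zeta|=1$. Then $F_\zeta$ has a local time, which
lies in $L^p(\RR)$ for some $p>1$. If $f$ is a cusp form, the local time is
positive almost everywhere on $F_\zeta([0,1])$.
\end{theorem}

\begin{theorem}\label{thLS}{\em (Generic level sets)}
Let $H$ be admissible and $|\zeta|=1$.

(1) For almost every $x\in[0,1]$ one has $\dim_HL(F_\zeta(x))=1-H$.

(2) If $f$ is a cusp form, then $\dim_HL(y)=1-H$ for almost every
$y\in F_\zeta([0,1])$.

(3) The graph of $F_\zeta$ has Hausdorff dimension $2-H$.
\end{theorem}

These theorems are proved in Sect.~\ref{secLT} and Sect.~\ref{secLS}.

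\subsection{Plane curves and additive twists}

For the complex function $F$ the borderline exponent is $H=\frac12$. There, as
for the Takagi function at $H=1$, the occupation measure is singular.

\begin{theorem}\label{thPC}{\em (Area threshold)}
Let $H$ be admissible.

(1) The curve $F([0,1])\subset\CC$ has Hausdorff dimension $\min(2,1/H)$.

(2) If $H<\frac12$, then $F$ has a local time in $L^p(\CC)$ for some $p>1$, and
the curve has positive area.

(3) If $H\ge\frac12$, then the curve has zero area.
\end{theorem}

Theorem \ref{thPC} is proved in Sect.~\ref{secPC}. For a cusp form, let
$L(\sigma,a/q)$ be the analytic continuation of $\sum c(n)e(na/q)n^{-\sigma}$.
Its critical strip is $0<\re\sigma<1$, and $L(\frac12+H,a/q)=F(a/q)$. Since $F$
is continuous and the reduced fractions $a/q$ equidistribute as $q\to\infty$,
the theorem has the following consequence.

\begin{coro}{\em (Distribution of additive twists)}
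Let $f$ be a holomorphic cusp form of weight $k\ge2$, or a Maass cusp form with
$\lambda>\frac14$, and let $\frac12<\sigma<\frac32$. The limit law of
$L(\sigma,a/q)$, for $a$ uniform in $(\ZZ/q\ZZ)^\times$ and $q\to\infty$, is
absolutely continuous on $\CC$ if $\sigma<1$. If $\sigma\ge1$ it is singular,
and its support has Hausdorff dimension $2/(2\sigma-1)$.
\end{coro}

At the central point $\sigma=\frac12$ the suitably normalized values are
asymptotically Gaussian (\cite{PR}, \cite{No}). For limit laws of quantum
modular forms of nonzero weight, and their freedom from atoms, see Bettin and
Drappeau \cite{BD}.

Taking $f=\sum_{n\in\ZZ}e(n^2z)$ and $H=\frac\beta2-\frac14$ gives the values
predicted by the random model of Lai, Lau and Zhang \cite{LLZ}.

\begin{coro}{\em (Riemann series)}
Let $1<\beta<\frac52$ and $\beta\ne2$. The graph of
$\sum_{n\ge1} n^{-\beta}\sin(2\pi n^2x)$ has Hausdorff dimension
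$\frac94-\frac\beta2$. The curve traced by $\sum_{n\ge1} n^{-\beta}e(n^2x)$ has
Hausdorff dimension $\min(2,\frac4{2\beta-1})$, and has positive area if and
only if $\beta<\frac32$.
\end{coro}

\subsection{Discussion}

The small pieces of $F$, rescaled, belong to a family $B(g,\cdot)$ indexed by
points $g$ of the modular space. Moving $g$ along a contracting horocycle tilts
$B(g,\cdot)$ by a linear function. The slope of the tilt is a function of the
same kind with exponent $1-H$, which we call the dual. If the values of the dual
have dimension $s^*$, a projection estimate shows that the values of $B$ have
dimension at least $\min(1,s^*/H)$. The Casimir equation shows that the dual of
the dual is $\lambda-H(1-H)$ times the original function. So each round trip
multiplies the dimension by $1/(H(1-H))\ge4$, until it reaches $1$. One further
step gives absolute continuity.

Several ingredients have precedents. Cocycles like $B$ were used by Bufetov and
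Forni \cite{BF} for horocycle flows. The use of a distribution of slopes goes
back to Ledrappier \cite{Le}, and underlies the work on Weierstrass graphs in
\cite{BBR}, \cite{Sh} and \cite{RS}. Our projection estimate is a
single-scale form of Falconer's Fourier argument \cite{Fa}. Liu
\cite[Theorem 5.2]{Li} iterated such an estimate to get the ratio $s^*/H$ for
Weierstrass functions. The proof of zero area begins like L\'evy's proof for
planar Brownian motion. What is new here is the duality that closes the
iteration, and the passage from it to densities, on the line and in the plane,
for each individual series.

The duality degenerates when $H(1-H)=\lambda$, and this paper proves no lower
bounds in that case. In particular it does not treat Riemann's own exponent
$\beta=2$. We also leave open whether the curve has interior points for all
$H<\frac12$.

\paragraph{Notation.}
We write $|E|$ for Lebesgue measure, $\|\nu\|$ for total variation, and $D(y,t)$
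for a closed ball in $\RR^d$. The letter $\ell$ denotes a functional
$\ell(z)=\re(\zeta z)$ with $|\zeta|=1$. Implied constants, and the positive
exponents $c$, may change from line to line. They may depend on $f$, $H$ and
fixed auxiliary exponents, but never on $\ell$.

\section{Preliminaries: Properties of Automorphic Series}

\subsection{The modular space}

Let $G$ be the metaplectic double cover of $SL_2(\RR)$, and let $\Gamma$ be a
subgroup of finite index in the preimage of $SL_2(\ZZ)$ that fixes $f$. We write
$\PP$ and $\EE$ for the invariant probability measure on $X=\Gamma\backslash G$
and its expectation. We use the lifts to $G$ of the one-parameter groups
$$
n_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
a_y=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad
m_h=\begin{pmatrix}1&0\\-h&1\end{pmatrix},
$$
and a lift $w$ of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.
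Then $w^2$ is central, and
$$
n_xa_y=a_yn_{x/y},\qquad m_ha_y=a_ym_{hy},\qquad m_h=wn_hw^{-1},\qquad
wa_yw^{-1}=a_{1/y}.
$$
Let $U$, $\bar U$, $A$ be the left-invariant derivatives along $n_t$, $m_t$,
$a_{e^t}$. By Moore's theorem \cite{Mo}, the flows $n_t$ and $a_{e^t}$ are mixing
on $X$.

The {\em height} is $\hgt(g):=\max_{0\ne p\in\ZZ^2}|pg|^{-2}$, which is the
largest imaginary part in the $SL_2(\ZZ)$-orbit of $g\cdot i$. It is a proper
function on $X$, bounded below, with $\PP(\hgt>K)\ll1/K$. It changes by a
bounded factor under right multiplication by elements of a compact set, and
$\hgt(ga_y)\le\max(y,1/y)\hgt(g)$.

The next lemma is standard. Parts (1) and (2) are Margulis's thickening
argument, and part (3) is an inequality of the type introduced in \cite{EMM}.

\begin{lemma}\label{leH}{\em (Expanding horocycles)}
Let $g_0\in X$ and $0<r\le1$.

(1) If $(x,u,v)$ is uniform in $[0,2]\times[0,1]\times[\frac12,1]$, then the point
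$g_0n_xm_ua_{vr}=g_0n_xa_{vr}m_{uvr}$ has density $O(\hgt(g_0))$ with respect
to $\PP$. Hence
\begin{equation}\label{tail}
|\{x\in[0,2]:\hgt(g_0n_xa_r)>K\}|\ll\hgt(g_0)/K .
\end{equation}

(2) The points $g_0n_xa_y$ with $0<x,y\le\frac12$ are dense in $X$.

(3) Let $V=\hgt^{1/4}$. There are a constant $C_0$ and arbitrarily large integers
$R$ such that
$$
\frac1R\sum_{j=0}^{R-1}V(gn_{j/R}a_{1/R})\le\frac12V(g)+C_0\qquad(g\in X).
$$
\end{lemma}

\paragraph{Proof.}
(1) The numbers $x,u,v$ are smooth coordinates on a compact piece of $G$. The
translate of this piece by $g_0$ maps to $X$ with multiplicity $O(\hgt(g_0))$, and
$a_r$ preserves $\PP$. Since $a_vm_{uvr}$ stays in a compact set,
(\ref{tail}) follows.

(2) By mixing, for small $r$ the points in (1) with $0<x<\frac12$ meet any given
open set. They lie within $O(r)$ of $g_0n_xa_{vr}$.

(3) For $p\in\RR^2$,
$$
\int_0^1|pn_xa_{1/R}|^{-1/2}dx\le R^{-1/4}\int_0^1|p_1x+p_2|^{-1/2}dx
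\ll R^{-1/4}|p|^{-1/2}.
$$
If $\hgt(g)$ is large in terms of $R$, the same vector of $\ZZ^2$ attains the
height of $g$ and of every $gn_xa_{1/R}$, $x\in[0,1]$. Otherwise all these
heights are bounded in terms of $R$. The average over $j$ is comparable to the
integral over $x$, uniformly in $R$. This gives the inequality for one large
$R$. Iteration gives it for all powers of $R$, with the constant doubled.
$~~~\Box$

\subsection{Self-similarity}

Put $M:=\hgt^\kappa$. Since $\kappa<1$, it is integrable.

\begin{defi}{\em
A {\em datum} is a pair $(\varphi,H)$, where $0<H<1$ and $\varphi:X\to\CC$ is a
smooth function which is $O(M)$, as is each of its left-invariant derivatives.
We associate to it the functions
\begin{align*}
W(g,x)&:=\int_0^1y^{H-1}\varphi(gn_xa_y)\,dy,\\
B(g,x)&:=\int_0^\infty y^{H-1}\big(\varphi(gn_xa_y)-\varphi(ga_y)\big)\,dy .
\end{align*}
For $Z\ge1$, let $\sF(Z)$ be the class of functions $W(g_0,\cdot)+b$ on $[0,2]$
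with $\hgt(g_0)\le Z$ and $\Lip(b)\le Z$.}
\end{defi}

We do not require $H>\kappa$ in a datum. By (\ref{tail}), $W(g,\cdot)$ is always
integrable on $[0,2]$. For $y\ge1$ and $0\le x\le2$, the difference
$\varphi(ga_yn_{x/y})-\varphi(ga_y)$ and its $x$-derivative are $O(M(ga_y)/y)$.
So $B(g,\cdot)-W(g,\cdot)$ has Lipschitz constant
$O(\int_1^\infty y^{H-2}M(ga_y)dy)$, which is an integrable function of $g$.
Therefore
\begin{equation}\label{Bsize}
\EE|B(g,x)|\ll1\quad(0\le x\le2),\qquad
B(g,\cdot)\in\sF(Z(g))\ \mbox{ with }\ \PP(Z(g)>K)\ll1/K .
\end{equation}
A change of variable in $y$ gives the self-similarity relation
\begin{equation}\label{ss}
B(g,x+rz)-B(g,x)=r^HB(gn_xa_r,z).
\end{equation}

Expanding to first order in $x$, we can also write
\begin{equation}\label{split}
B(g,x)=W(g,x)-W(g,0)+xS(g)+B_2(g,x),
\end{equation}
where
$$
S(g)=\int_1^\infty y^{H-2}U\varphi(ga_y)\,dy,\qquad
B_2(g,x)=\int_1^\infty y^{H-3}\int_0^x(x-v)\,U^2\varphi(ga_yn_{v/y})\,dv\,dy .
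$$
The function $B_2$ is jointly continuous, since $H+\kappa<2$. If $H>\kappa$, then
$W$ is jointly continuous as well, and $|W(g,x)|\ll M(g)$ for $0\le x\le2$.

\begin{lemma}\label{leRep}{\em (Integral representation)}
Let $\kappa<H<1$. There is a datum $(\varphi,H)$ such that
$F=W(1,\cdot)+b$ with $b$ smooth and periodic, $B(1,x)=F(x)-F(0)$, and
\begin{equation}\label{cas}
\bar UU\varphi=(A^2+A+\lambda)\varphi .
\end{equation}
\end{lemma}

\paragraph{Proof.}
Let $\varphi_0(g)=(f|g)(i)$ be the usual lift of $f$ to $X$, so that
$\varphi_0(n_xa_y)=y^{k/2}f(x+iy)$. It and its derivatives are $O(M)$. It is an
eigenfunction of the Casimir operator $A^2+A-\bar UU$ with eigenvalue $-\lambda$,
and so is $U\varphi_0$.

In the holomorphic case, integrate the nonconstant Fourier terms of
$\varphi_0(n_xa_y)$ against $y^{H-1}dy$ over $(0,\infty)$. The result is a
nonzero multiple of (\ref{defF}), so we take for $\varphi$ a multiple of
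$\varphi_0$. In the Maass case, $\varphi_0$ and $U\varphi_0$ give nonzero multiples
of
$$
\sum_{n\ne0}c(n)|n|^{-1/2-H}e(nx)\qquad\mbox{and}\qquad
\sum_{n\ne0}{\rm sgn}(n)c(n)|n|^{-1/2-H}e(nx),
$$
because the Mellin transform of $K_{it}$ is a product of gamma functions. We
take the linear combination that gives (\ref{defF}). In both cases the nonconstant
terms decay exponentially as $y\to\infty$, so $b$ is smooth. $~~~\Box$\medskip

For cusp forms these integrals are holomorphic in $\re H>0$. This justifies the
identity $L(\frac12+H,a/q)=F(a/q)$ used in the introduction.

\subsection{Pieces of a fixed function}

Put $\Phi_{x,r}(z):=r^{-H}(\Phi(x+rz)-\Phi(x))$. If $\Phi=W(g_0,\cdot)+b$ and
$g_1=g_0n_xa_r$, then
\begin{equation}\label{piece}
\Phi_{x,r}(z)=\int_0^{1/r}y^{H-1}\big(\varphi(g_1n_za_y)-\varphi(g_1a_y)\big)dy+b_{x,r}(z),
\qquad\Lip(b_{x,r})\le r^{1-H}\Lip(b).
\end{equation}
The next lemma says that a random small piece of a fixed function looks like
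$B(g,\cdot)$ for a random $g$.

\begin{lemma}\label{leCmp}{\em (Comparison)}
Let $\Phi=W(g_0,\cdot)+b\in\sF(Z)$ and $0<r\le1$. Let $(x,u,v)$ be uniform in
$[0,1]^2\times[\frac12,1]$, and put $g=g_0n_xm_ua_{vr}$. Then $g$ has density
$O(Z)$, and the mean of $\|\Phi_{x,vr}-B(g,\cdot)\|_{L^1[0,1]}$ is $O(Zr^c)$.
\end{lemma}

\paragraph{Proof.}
The first assertion is Lemma \ref{leH}(1). Put $g_1=g_0n_xa_{vr}$, so that
$g=g_1m_h$ with $0\le h\le r$. We compare the integral in (\ref{piece}) with
the one defining $B(g,z)$. In each, the difference of values of $\varphi$ has
mean modulus $O(Z\min(1,1/y))$, by Lemma \ref{leH}(1). So the ranges
$y<r^{1/2}$ and $y>r^{-1/2}$ contribute $O(Zr^c)$, and so does $b_{x,vr}$. In the
remaining range, for $0\le z\le1$,
$$
gn_za_y=g_1n_za_y\,q,\qquad q=(n_za_y)^{-1}m_h(n_za_y)=1+O(r^{1/2}).
$$
This range contributes $O(Zr^{1/2}\int_0^{r^{-1/2}}y^{H-1}dy)=O(Zr^{(1-H)/2})$.
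$~~~\Box$

\section{The Dual Series}

\begin{defi}{\em
The {\em dual} of a datum $(\varphi,H)$ is the datum $(\varphi^*,1-H)$, where
$\varphi^*(g):=(U\varphi)(gw^{-1})$. We write $B^*$ for the function $B$ of the
dual, and $B^{**}$ for that of the dual of the dual.}
\end{defi}

\begin{theorem}\label{thDual}{\em (Duality)}
(1) For every datum and all $x,h\in[0,1]$,
\begin{equation}\label{dual}
\EE\Big|B\Big(gm_h,\frac x{1+hx}\Big)-B(g,x)-x\,B^*(gw,h)\Big|\ll h .
\end{equation}

(2) If $\varphi$ satisfies (\ref{cas}), then for each $x$ and almost every $g$,
$$
B^{**}(g,x)=\big(\lambda-H(1-H)\big)\,B(gw^{-2},x).
$$
\end{theorem}

The last term in (\ref{dual}) has size $h^{1-H}$, so it dominates the error.

\paragraph{Proof.}
(1) In this proof $O(h)$ refers to the norm of $L^1(X)$. By invariance of $\PP$,
right translation by $q$ changes any fixed derivative of $\varphi$ by at most a
constant times the distance from $q$ to $1$, in this norm. Put $\tilde x=x/(1+hx)$.
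We treat the terms of (\ref{split}) in turn.

A matrix calculation gives $m_hn_{\tilde x}=n_xq$, where $q=1+O(h)$ is lower
triangular. So $a_y^{-1}qa_y=1+O(h)$ for $y\le1$, and
$$
W(gm_h,\tilde x)=W(g,x)+O(h),\qquad W(gm_h,0)=W(g,0)+O(h).
$$
In the last two terms of (\ref{split}) we may replace $\tilde x$ by $x$ at a cost
of $O(h)$. Since $m_ha_y=a_ym_{hy}$,
$$
\EE|B_2(gm_h,x)-B_2(g,x)|\ll\int_1^\infty y^{H-3}\,hy\,dy\ll h .
$$
For the same reason,
$$
S(gm_h)-S(g)=\int_0^\infty y^{H-2}\big(U\varphi(gm_ha_y)-U\varphi(ga_y)\big)dy+O(h),
$$
as the added range $y<1$ contributes $O(\int_0^1y^{H-2}hy\,dy)$. Now
$m_ha_y=wn_ha_{1/y}w^{-1}$. Replacing $y$ by $1/y$ turns the last integral into
$$
\int_0^\infty y^{-H}\big(\varphi^*(gwn_ha_y)-\varphi^*(gwa_y)\big)dy=B^*(gw,h).
$$

(2) We have
$$
\varphi^{**}(g)=\frac d{dt}\Big|_{t=0}U\varphi(gw^{-1}n_tw^{-1})
=(\bar UU\varphi)(gw^{-2})=\big((A^2+A+\lambda)\varphi\big)(gw^{-2}).
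$$
In the integral defining $B$, the operator $A$ acts as $y\,\partial_y$. By
integration by parts it acts as multiplication by $-H$. The boundary terms
tend to $0$ in $L^1(X)$, being $O(y^H)$ at $0$ and $O(y^{H-1})$ at $\infty$.
$~~~\Box$

\section{Structure of Random Occupation Measures}

In this section we study the occupation measure of $B(g,\cdot)$ for random $g$.
We treat two cases together:
$$
d=1,\quad Y_g=\ell B(g,\cdot);\qquad\qquad d=2,\quad Y_g=B(g,\cdot).
$$
For $Y:[0,1]\to\RR^d$ and a measure $\nu$ on $\RR^d$, put
$$
\Hv(Y,t,s):=\{x\in[0,1]:\nu_Y(D(Y(x),t))>t^s\},\qquad
\omega(\nu,t):=\sup_{|v|\le t}\|\nu(\cdot+v)-\nu\| .
$$
The non-heavy points that $Y$ maps into a given set of diameter $t$ have
measure at most $t^s$.

\begin{defi}{\em
A datum has one of the following properties if the stated bound holds for some
$c>0$, uniformly in $\ell$ and in $0<t\le1$.
\begin{align*}
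\bP_d(s)&:\quad\EE\,|\Hv(Y_g,t,s)|\ll t^c;\\
\bP^\sharp(s)&:\quad\EE\,\sup\nolimits_\ell|\Hv(\ell B(g,\cdot),t,s)|\ll t^c;\\
\bA_d&:\quad\EE\,\omega(\nu_{Y_g},t)\ll t^c .
\end{align*}}
\end{defi}

Property $\bP_d(0)$ always holds. Property $\bP_d(s)$ implies $\bP_d(s')$ for
$s'<s$, both for the same datum and for any nonzero real multiple of it.

\subsection{An initial estimate}

\begin{lemma}\label{leInit}
The datum of Lemma \ref{leRep} has $\bP_1(s)$ for some $s>0$.
\end{lemma}

\paragraph{Proof.}
Let $B^\circ(g,x)$ be the right side of (\ref{split}) with the term $xS(g)$
omitted. It is jointly continuous because $H>\kappa$.

\paragraph{Claim.} {\em For no $g$ and $\ell$ is $\ell B^\circ(g,\cdot)$ affine on
$[0,1]$.}\medskip

Fix $\ell$. The set of $g$ for which it is affine is closed. By (\ref{ss}) and
continuity, $B^\circ(g,x+rz)-r^HB^\circ(gn_xa_r,z)$ is affine in $z$ for every
$g$. So if the set contains $g$, it contains $gn_xa_r$ for $0<x,r\le\frac12$, and
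by Lemma \ref{leH}(2) it is all of $X$. Taking $g=1$, we find that the periodic
function $\ell F$ is affine on $[0,1]$, hence constant. This is impossible,
since $F\neq0$ has only positive frequencies. The claim follows.\medskip

Let $\sK=\{V\le4C_0\}$, a compact set. There is $\rho_0>0$ with the following
property: for all $g\in\sK$, all $\ell$ and every real affine function $P$, we have
$|\ell B^\circ(g,\cdot)-P|\ge\rho_0$ on some subinterval of $[0,1]$ of length
$\rho_0$. For large $P$ this is clear, and for bounded $P$ it follows from the
claim by compactness. Fix $R\ge2/\rho_0$ as in Lemma \ref{leH}(3).

Fix $g$ (outside a null set), $\ell$, $y\in\RR$ and $N\ge1$, and let
$$
E=\{x\in[0,1]:|\ell B(g,x)-y|<\rho_0R^{-NH}\}.
$$
To an $R$-adic interval $J=[x,x+r]$ attach the point $g_J=gn_xa_r$. Call $J$
{\em alive} if it meets $E$. If $r>R^{-N}$ and $g_J\in\sK$, then (\ref{ss}) and
the choice of $\rho_0$ show that at least one of the $R$ children of $J$ is not
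alive. Put $\Psi=1+V/(6RC_0)$. We assert that for $r>R^{-N}$,
$$
\frac1R\sum_{J'\ {\rm alive\ child\ of}\ J}\Psi(g_{J'})\le\vartheta\,\Psi(g_J),
$$
with a constant $\vartheta<1$. If $g_J\in\sK$, the left side is at most
$1-\frac1R+\frac1{2R}$. If $g_J\notin\sK$, the average of $V$ over all the children
is at most $\frac34V(g_J)$, and $V(g_J)>4C_0$. This proves the assertion.

Iterating it gives $|E|\le\vartheta^N\Psi(g)$. Hence there is $s>0$ such that
$\nu_{Y_g}(D(y,t))\ll V(g)t^{2s}$ for all $y$ and $t$. The heavy set is therefore
empty unless $V(g)\gg t^{-s}$, an event of probability $O(t^{4s})$. $~~~\Box$

\subsection{The gain in dimension}

Fix a smooth, compactly supported $\chi\ge0$ on $\RR^d$, of integral $1$ and
positive on $D(0,2)$. Put $\chi_\delta(y)=\delta^{-d}\chi(y/\delta)$,
$\psi_\delta=\chi_\delta-\chi_{2\delta}$ and $\psi=\psi_1$. For probability measures
we have the elementary bounds
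\begin{gather}
\|\psi_\delta*(\nu_Y-\nu_{Y'})\|_1\ll\delta^{-1}\|Y-Y'\|_{L^1[0,1]},\label{el1}\\
\|\psi_\delta*\nu\|_1+\|\nu-\chi_\delta*\nu\|\ll\omega(\nu,\delta),\label{el2}\\
\omega(\nu,t)\ll\sqrt t+\sum_{j\ge1}\|\psi_{2^{-j}\sqrt t}*\nu\|_1 .\label{el3}
\end{gather}
For the last, note that $\nu-\chi_{\sqrt t}*\nu=\sum_{j\ge1}\psi_{2^{-j}\sqrt t}*\nu$.
To be able to discard small amounts of mass we use the norms
$$
\|\Psi\|_{[T]}:=\inf\{\|\Psi_1\|_1+T^{-1/2}\|\Psi_2\|_2:\ \Psi=\Psi_1+\Psi_2\}.
$$
They decrease as $T$ increases, and they are at most $\|\Psi\|_1$.

\begin{prop}\label{prGain}{\em (Gain in dimension)}
Let $0\le s\le d$ and $s^*>Hs$. Suppose that a datum $(\varphi,H)$ has
$\bP_d(s)$. Suppose that its dual has $\bP_1(s^*)$ if $d=1$, or
$\bP^\sharp(s^*)$ if $d=2$, with exponent $c^*$. Put
$\gamma=\frac H4\min(s^*-Hs,\,c^*)$. Then
$$
\EE\,\|\psi_\delta*\nu_{Y_g}\|_{[\delta^{s+\gamma-d}]}\ll\delta^c\qquad(0<\delta\le1).
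$$
\end{prop}

It is important that $\gamma$ does not depend on the exponent $c$ in $\bP_d(s)$.

\paragraph{Proof.}
We may take $\delta$ small. Fix a small $\eps>0$ and set
$$
r=\delta^{H/2},\qquad\eta=\delta/r,\qquad h_0=\eta^{1/(1-H)},\qquad
K=\delta^{-\eps},\qquad\rho=\lceil K^2/r\rceil^{-1}.
$$
Then $h_0/\delta$, $\delta/\rho^H$ and $K\rho^H$ are bounded by positive powers of
$\delta$, and $\eta\le\rho^H$. The last inequality holds for small $\eps$
because $1-\frac H2>\frac{H^2}2$. Divide $[0,1]$ into intervals $J$ of length
$\rho$, with left endpoints $x_J$.

\paragraph{Step 1: Tilting.}
By invariance of $\PP$ we may replace $g$ by $gm_{h_0u}$ and average over
$u\in[0,1]$. By (\ref{ss}) for the dual,
$B^*(gw,h_0u)=\eta B^*(gwa_{h_0},u)$. Let $\theta(u)\in\RR^d$ be
$\ell B^*(gwa_{h_0},u)$ if $d=1$, and $B^*(gwa_{h_0},u)$ if $d=2$. Write $Y=Y_g$ and
$$
Y^u(x):=Y(x)+\eta\,\theta(u)\,x_J\qquad(x\in J).
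$$
The substitution $x\mapsto x/(1+hx)$ changes Lebesgue measure on $[0,1]$ by $O(h)$
in total variation. So (\ref{dual}), (\ref{Bsize}) and (\ref{el1}) show that
replacing $Y_{gm_{h_0u}}$ by $Y^u$ changes $\psi_\delta*\nu$, in mean $L^1$ norm, by
$$
O\big(h_0/\delta+\eta\rho/\delta\big)=O(\delta^c).
$$
We also discard the pairs $(g,u)$ with $|\theta(u)|>K$, at a cost of $O(1/K)$.

Let $p(g)$ be the supremum of $|\Hv(\xi\cdot\theta,r,s^*)|$ over unit vectors
$\xi\in\RR^d$. The hypothesis on the dual gives $\EE p\ll r^{c^*}$.

\paragraph{Step 2: Good points.}
Call $x\in J$ {\em good} if
\begin{itemize}
\item[(i)] $\nu_Y(D(Y(x),3K\rho^H))\le(3K\rho^H)^s$;
\item[(ii)] $|\{x'\in J:|Y(x')-Y(x)|\le\delta\}|\le\rho\,(\delta/\rho^H)^s$;
\item[(iii)] $|\{x'\in J:|Y(x')-Y(x)|\le K\rho^H\}|\ge\rho/2$.
\end{itemize}
These conditions do not involve $u$. The points that are not good have mean
measure $O(\delta^c)$. For (i) this is $\bP_d(s)$. For (ii) it is $\bP_d(s)$ at the
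point $gn_{x_J}a_\rho$, by (\ref{ss}). For (iii) it follows from (\ref{ss}),
(\ref{Bsize}) and Markov's inequality.

Let $\nu^u$ be the image under $Y^u$ of Lebesgue measure on the good points. By
the definition of the norm and Cauchy--Schwarz, it now suffices to prove
\begin{equation}\label{goal}
\EE\int_{|\theta(u)|\le K}\|\psi_\delta*\nu^u\|_2^2\,du\ll\delta^{s+\gamma-d+c}.
\end{equation}

Tile $\RR^d$ by cubes $Q$ of side $K\eta$. Let $\mu_{Q,J}$ be the image under $Y$ of
Lebesgue measure on the good points of $J\cap Y^{-1}(Q)$. By (ii),
\begin{equation}\label{ball}
\mu_{Q,J}(D(y,\delta))\ll\rho\,(\delta/\rho^H)^s\qquad(y\in\RR^d).
\end{equation}
For each $Q$, the number of $J$ with $\mu_{Q,J}\ne0$ is at most
\begin{equation}\label{count}
N:=2\rho^{-1}(3K\rho^H)^s\ll K^2\rho^{Hs-1}.
\end{equation}
Indeed, fix a good $x_0$ with $Y(x_0)\in Q$. By (iii) and $\eta\le\rho^H$, at least half of
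each such $J$ is mapped into $D(Y(x_0),3K\rho^H)$. Now apply (i) at $x_0$.

The measure $\nu^u$ is the sum of the $\mu_{Q,J}$, translated by
$\eta\theta(u)x_J$. When $|\theta(u)|\le K$, the contributions of different cubes to
$\psi_\delta*\nu^u$ have supports of bounded overlap. So by Plancherel,
\begin{equation}\label{planch}
\|\psi_\delta*\nu^u\|_2^2\ll\sum_Q\int|\hat\psi(\delta\xi)|^2\,
\Big|\sum_J\hat\mu_{Q,J}(\xi)\,e\big(-x_J\,\eta\,\xi\cdot\theta(u)\big)\Big|^2d\xi .
\end{equation}

\paragraph{Step 3: Averaging over the slope.}
Let $P(\tau)=\sum_Jz_Je(-x_J\tau)$ have at most $N$ nonzero coefficients. We claim
that for $\xi\ne0$,
\begin{equation}\label{sieve}
\int_{|\theta(u)|\le K}|P(\eta\,\xi\cdot\theta(u))|^2du\ll
\Big(\frac{r^{s^*}}\rho\big(|\delta\xi|+|\delta\xi|^{-1}\big)+pN\Big)\sum_J|z_J|^2 .
\end{equation}
The points $u$ of $\Hv(\frac\xi{|\xi|}\cdot\theta,r,s^*)$ contribute at most
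$pN\sum|z_J|^2$, by Cauchy--Schwarz. Consider the other $u$. Since
$\eta|\xi|=|\delta\xi|/r$, those for which $\tau=\eta\,\xi\cdot\theta(u)$ lies in a given
unit interval have measure $O(r^{s^*}(1+|\delta\xi|^{-1}))$. Also
$|\tau|\le|\delta\xi|/\rho$, so $\tau$ ranges over $O(1+|\delta\xi|)$ periods of $P$,
the period being the integer $1/\rho$. Finally, the frequencies $x_J$ lie in
$[0,1]$, so
$$
\sum_{0\le j<1/\rho}\ \max_{[j,j+1]}|P|^2\ll\int_0^{1/\rho}\big(|P|^2+|P'|^2\big)d\tau
\ll\rho^{-1}\sum_J|z_J|^2 .
$$
Multiplying these three bounds proves (\ref{sieve}).

\paragraph{Step 4: Conclusion.}
Since $\hat\psi(0)=0$, we have
$|\hat\psi(\xi)|^2(|\xi|+|\xi|^{-1})\ll(1+|\xi|^2)^{-2}$. The Fourier transform of the
right side is bounded and decays exponentially. Hence every finite measure
$\mu$ satisfies
$$
\int(1+|\delta\xi|^2)^{-2}|\hat\mu(\xi)|^2d\xi\ll\delta^{-d}\,\|\mu\|\,\sup_y\mu(D(y,\delta)).
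$$
Insert (\ref{sieve}) in (\ref{planch}), and use this bound together with
(\ref{ball}), (\ref{count}) and $\sum\|\mu_{Q,J}\|\le1$. We obtain
$$
\int_{|\theta(u)|\le K}\|\psi_\delta*\nu^u\|_2^2\,du\ll
\Big(\frac{r^{s^*}}\rho+pN\Big)\delta^{-d}\rho\Big(\frac\delta{\rho^H}\Big)^s
\ll K^4\delta^{s-d}\big(r^{s^*-Hs}+p\big).
$$
The mean of the right side is $O(\delta^{s-d+2\gamma-4\eps})$. Taking
$\eps\le\gamma/8$ gives (\ref{goal}). $~~~\Box$

\subsection{Iteration}

\begin{lemma}\label{leConv}
Suppose that $\EE\|\psi_\delta*\nu_{Y_g}\|_{[\delta^{s-d}]}\ll\delta^c$ for
$0<\delta\le1$, where $s>0$. If $s<d$, then $\bP_d(s')$ holds for all $s'<s$. If
$s\ge d$, then $\bA_d$ holds, and so does $\bP_d(s')$ for all $s'<d$.
\end{lemma}

\paragraph{Proof.}
Write $\nu=\nu_{Y_g}$. First let $s<d$. Given a small $t$, put $T=t^{s-d}$ and
choose $t_1=2^jt$ with $t_1^{-d}\asymp T^{1/2}$. Then
$$
\chi_t*\nu=\chi_{t_1}*\nu+\sum_{i=0}^{j-1}\psi_{2^it}*\nu .
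$$
The first term has $[T]$-norm $O(T^{-1/2}t_1^{-d/2})=O(T^{-1/4})$. By hypothesis the
sum has mean $[T]$-norm $O(t_1^c)$. So $\EE\|\chi_t*\nu\|_{[T]}\ll t^c$.

The set $E=\{\chi_t*\nu>T\}$ has measure at most $1/T$, and therefore
$\int_E\chi_t*\nu\le\|\chi_t*\nu\|_{[T]}$. If $\nu(D(y,t))>Ct^s$ with a large
constant $C$, then $D(y,t)\subset E$. So the $\nu$-measure of the set of such $y$ is
$O(\int_E\chi_t*\nu)$. This proves $\bP_d(s')$.

Now let $s\ge d$. The $L^1$ norm of $\psi_\delta*\nu$ on $D(0,\delta^{-\eps})$ is
$O(\delta^{-\eps}\|\psi_\delta*\nu\|_{[1]})$. Outside that ball it has mean
$O(\delta^\eps)$, by (\ref{Bsize}). For small $\eps$ we get
$\EE\|\psi_\delta*\nu\|_1\ll\delta^c$. This gives $\bA_d$ by (\ref{el3}). It also gives
the hypothesis of the lemma for every $s<d$. $~~~\Box$

\begin{lemma}\label{leIter}
Let $s^*>0$. Suppose that the dual of $(\varphi,H)$ has $\bP_1(s^*)$ if $d=1$, or
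$\bP^\sharp(s^*)$ if $d=2$. Then $(\varphi,H)$ has $\bP_d(s)$ for all
$s<\min(d,s^*/H)$. If $s^*>dH$, it has $\bA_d$.
\end{lemma}

\paragraph{Proof.}
Fix $s_1\le d$ with $Hs_1<s^*$. For $s\le s_1$ the number $\gamma$ in
Proposition \ref{prGain} is bounded below. Start from $\bP_d(0)$. Each use of
that proposition and Lemma \ref{leConv} either raises $s$ by $\gamma/2$, keeping it
below $d$, or proves $\bA_d$ and $\bP_d(s)$ for all $s<d$. After finitely many steps
we have either passed $s_1$ or reached the second alternative. If $s^*>dH$, take
$s_1=d$, which cannot be passed. $~~~\Box$

\begin{theorem}\label{thAC}{\em (Random local times)}
If $H$ is admissible, then the datum of Lemma \ref{leRep} and its dual both have
$\bA_1$.
\end{theorem}

\paragraph{Proof.}
Let $s_0$ and $s_0^*$ be the suprema of the $s\in[0,1]$ for which the datum,
respectively its dual, has $\bP_1(s)$. By Theorem \ref{thDual}(2) and (\ref{adm}),
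the corresponding supremum for the dual of the dual is again $s_0$. So
Lemma \ref{leIter}, applied to the dual and to the datum, gives
$$
s_0^*\ge\min\Big(1,\frac{s_0}{1-H}\Big),\qquad s_0\ge\min\Big(1,\frac{s_0^*}H\Big).
$$
Since $s_0>0$ by Lemma \ref{leInit}, these force $s_0=s_0^*=1$. The last
assertion of Lemma \ref{leIter} now applies to both. $~~~\Box$

\section{Existence of Local Times}\label{secLT}

So far $g$ has been random, whereas $F$ corresponds to the single point $g=1$.
The power saving in $\bA_d$ lets us pass to every point.

\begin{prop}\label{prTr}{\em (Transfer)}
Suppose that a datum has $\bA_d$, and let $\Phi\in\sF(Z)$. Let $\nu$ be the
occupation measure on $[0,1]$ of $\ell\Phi$ if $d=1$, or of $\Phi$ if $d=2$. Then
\begin{equation}\label{unif}
\nu(E)\ll Z|E|^c\qquad\mbox{for every Borel set }E\subset\RR^d .
\end{equation}
In particular $\nu$ has a density in $L^p$ for some $p>1$.
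\end{prop}

\paragraph{Proof.}
We suppress $\ell$. Given $\delta$, put $r=\delta^{(1-\eps)/H}$ and take $x,u,v,g$ as
in Lemma \ref{leCmp}. For $z$ uniform in $[0,1]$, the law of $x+vrz$ differs from
Lebesgue measure on $[0,1]$ by $O(r)$. So, up to $O(r)$, the measure $\nu$ is an average
of translates of the occupation measures of $(vr)^H\Phi_{x,vr}$. Put
$\delta_v=\delta(vr)^{-H}\in[\delta^\eps,2\delta^\eps]$. By (\ref{el1}) and (\ref{el2}),
$$
\|\psi_{\delta_v}*\nu_{\Phi_{x,vr}}\|_1\ll\omega(\nu_{Y_g},2\delta^\eps)
+\delta^{-\eps}\|\Phi_{x,vr}-B(g,\cdot)\|_{L^1[0,1]} .
$$
Averaging, and using Lemma \ref{leCmp} and $\bA_d$, we get
$$
\|\psi_\delta*\nu\|_1\ll r+Z\delta^{c\eps}+Z\delta^{-\eps}r^c .
$$
Here $c$ is independent of $\eps$, so for small $\eps$ the right side is $Z$ times a
positive power of $\delta$. Then (\ref{el3}) gives $\omega(\nu,t)\ll Zt^c$, and
(\ref{el2}) gives $\nu(E)\ll Zt^c+t^{-d}|E|$ for all $t\le1$. Choosing
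$t=|E|^{1/(2d)}$ proves (\ref{unif}), which is trivial if $|E|\ge1$.

The set where the density exceeds $K$ has measure at most $1/K$, so its
$\nu$-measure is $O(ZK^{-c})$. Hence the density lies in $L^p$ for $p<1+c$.
$~~~\Box$\medskip

From now on we use the datum of Lemma \ref{leRep}. By (\ref{piece}), for
$0<r\le1$ we have $F_{x,r}-W(n_xa_r,\cdot)$ Lipschitz on $[0,2]$, with constant
$O(\Lambda(x,r))$, where
\begin{equation}\label{Lam}
\Lambda(x,r):=1+\int_1^{1/r}y^{H-2}M(n_xa_{ry})\,dy .
\end{equation}

\paragraph{Proof of Theorem \ref{thLT}.}
The first assertion follows from Theorem \ref{thAC} and Proposition \ref{prTr},
since $F\in\sF(Z)$ for some $Z$.

Let $f$ be a cusp form. Then $M=1$, so the functions $\Lambda$ and $F_{x,r}$ are
uniformly bounded. Let $E$ be the set of $y\in F_\zeta([0,1])$ at which the local
time vanishes, and suppose that $|E|>0$. Choose a Lebesgue density point $y$ of $E$
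that is not the value of $F_\zeta$ at a rational. Then $y=F_\zeta(x)$ with $x$
irrational.

The set of $z$ in the upper half-plane whose $SL_2(\ZZ)$-orbit reaches above height
$1$ is a disjoint union of open horodiscs based at rational points and at $\infty$.
The ray $x+ir$, $r\to0$, cannot stay in one of them. So there are
$r_j\to0$ with $\hgt(n_xa_{r_j})\le1$. Then $F_{x,r_j}\in\sF(Z)$ with $Z$ independent
of $j$. The set $F_\zeta^{-1}(E)$ is null. Hence the occupation measure of
$\re(\zeta F_{x,r_j})$ is carried by
$$
r_j^{-H}\big((D(y,Cr_j^H)\setminus E)-y\big)
$$
for a constant $C$. The measure of this set tends to $0$, which contradicts
(\ref{unif}). $~~~\Box$

\section{Dimension of Level Sets: Abscissa and Ordinate Views}\label{secLS}

Let $J=[x,x+r]$ run over the dyadic subintervals of $[0,1]$ of length $r=2^{-n}$,
and put $F_J=F_{x,r}$. The quantities $\hgt(n_xa_r)$ and $\Lambda(x,r)$ change by
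bounded factors as $x$ moves within one such interval. So (\ref{tail}) and
Minkowski's inequality show that $M(n_xa_r)^p$ and $\Lambda(x,r)^p$ have bounded
averages over $J$, whenever $p\ge1$ and $\kappa p<1$. Since
$\osc F_J\ll M(n_xa_r)+\Lambda(x,r)$, we conclude that
\begin{equation}\label{osc}
\sum_J(\osc_JF)^p\ll r^{Hp-1}\qquad(p\ge1,\ \kappa p<1).
\end{equation}
We also conclude that the proportion of $J$ with $F_J\notin\sF(K)$ is $O(1/K)$.

\paragraph{Proof of Theorem \ref{thLS}.}
We begin with the upper bounds. By (\ref{osc}) with $p=1$, the graph is covered by
$O(r^{H-2})$ squares of side $r$, so its dimension is at most $2-H$. Let $N_n(y)$ be
the number of $J$ that meet $L(y)$. The same bound gives
$\int N_n(y)dy\ll2^{n(1-H)}$. By Borel--Cantelli, $\dim_HL(y)\le1-H$ for almost
every $y$.

For the lower bounds, let $\Theta$ be the local time of $F_\zeta$, and let $\Theta_J$
be the density of the image of Lebesgue measure on $J$. Fix a large constant $C$.
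The set $E_J=\{\Theta_J>n^Cr^{1-H}\}$ has measure at most $n^{-C}r^H$. If
$F_J\in\sF(n^2)$, then by (\ref{unif}) the points $x\in J$ with $F_\zeta(x)\in E_J$ form
a fraction $O(n^{2-Cc})=O(n^{-2})$ of $J$. The other intervals have total length
$O(n^{-2})$. So for almost every $x$, the interval $J_n(x)$ containing $x$ satisfies
\begin{equation}\label{locdim}
\Theta_{J_n(x)}(F_\zeta(x))\le n^C2^{-n(1-H)}\qquad\mbox{for all large }n .
\end{equation}

Disintegrate Lebesgue measure on $[0,1]$ as $\int\sigma_y\,\Theta(y)dy$, where
$\sigma_y$ is a probability measure on $L(y)$. For almost every $y$ with
$\Theta(y)>0$, we have $\sigma_y(J)=\Theta_J(y)/\Theta(y)$ for all dyadic $J$, and
(\ref{locdim}) holds for $\sigma_y$-almost every $x$. Billingsley's lemma
\cite[Sect.~1.4]{BP} says that a set carrying a measure of lower dyadic local
dimension at least $s$ almost everywhere has dimension at least $s$. Therefore
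$$
\dim_HL(y)=1-H\qquad\mbox{for almost every $y$ with }\Theta(y)>0 .
$$
This is assertion (1). Assertion (2) follows by Theorem \ref{thLT}.

Finally, Marstrand's slicing theorem \cite[Sect.~1.6]{BP} says that almost every
horizontal section of a plane set of dimension $s\ge1$ has dimension at most $s-1$.
The set $\{\Theta>0\}$ has positive measure, so the graph has dimension at least $2-H$.
This proves (3). $~~~\Box$

\section{Size of the Plane Curve}\label{secPC}

We now prove Theorem \ref{thPC}. We first show that {\em the dual datum has
$\bP^\sharp(s^*)$ for every $s^*<1$}. For any probability measure $\nu$ on $\RR$,
the set $\{y:\nu(D(y,t))>t^{s^*}\}$ has measure at most $2t^{1-s^*}$. Apply
Theorem \ref{thAC}, Proposition \ref{prTr} and (\ref{Bsize}) to the dual. They give,
simultaneously for all $\ell$,
$$
|\Hv(\ell B^*(g,\cdot),t,s^*)|\ll\min\big(1,\,Z(g)t^{c(1-s^*)}\big).
$$
The mean of the right side is bounded by a positive power of $t$, as required.

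By Lemma \ref{leIter}, our datum has $\bP_2(s)$ for all $s<\min(2,1/H)$, and it has
$\bA_2$ if $H<\frac12$. In the latter case Proposition \ref{prTr} proves
assertions (1) and (2) of the theorem.

\subsection{Dimension of the curve}

Let $H\ge\frac12$. Since $\kappa<H$, we may take $p=1/H$ in (\ref{osc}). This gives
$\dim_HF([0,1])\le1/H$, and hence zero area if $H>\frac12$.

For the lower bound, fix $s<1/H$ and a small $\eps>0$, and write $\nu=\nu_F$. Given a
small $t$, put
$$
t'=t^{1+\eps},\qquad r^H=t^{1+\eps^2},\qquad\tau=t'/r^H=(t'/t)^{1-\eps}.
$$

\paragraph{Claim.} {\em We can write $\nu=\nu'+\nu''$, with nonnegative parts,
so that $\|\nu''\|\ll t^c$ and $\nu'(D(y,t'))\ll\tau^s\nu(D(y,t))$ for all
$y\in\CC$.}\medskip

Take $x,u,v,g$ as in Lemma \ref{leCmp} for $\Phi=F$, and let $z$ be uniform in
$[0,1]$. By periodicity, $F(x+vrz)$ has law $\nu$. Call $z$ {\em good} if
$z\notin\Hv(B(g,\cdot),\tau,s)$ and
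$$
|F_{x,vr}(z)-B(g,z)|\le\tau,\qquad|F_{x,vr}(z)|\le\tfrac14t^{-\eps^2},\qquad
\|F_{x,vr}\|_{L^1[0,1]}\le\tfrac18t^{-\eps^2}.
$$
By $\bP_2(s)$, Lemma \ref{leCmp} and (\ref{Bsize}), this fails with probability
$O(\tau^c+r^c/\tau+t^{\eps^2})$. For small $\eps$ that is a positive power of $t$. Let
$\nu'$ be the part of $\nu$ coming from good $z$.

Fix $x,u,v$ and $y$. For the good $z$ with $F(x+vrz)\in D(y,t')$, the values $B(g,z)$
lie in a disc of radius $O(\tau)$. So these $z$ have measure $O(\tau^s)$. If there is
at least one of them, then $|F(x)-y|\le t'+t/4$, and the bound on the $L^1$ norm
shows that $F(x+vrz')\in D(y,t)$ for at least half of all $z'\in[0,1]$. Averaging over
$x,u,v$ proves the claim.\medskip

By the Besicovitch covering theorem, the set of $y$ with
$\nu''(D(y,t'))>\frac12\nu(D(y,t'))$ has $\nu$-measure $O(\|\nu''\|)$. Use this along a
sequence with $t_{j+1}=t_j^{1+\eps}$. By Borel--Cantelli, for $\nu$-almost every $y$
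and all large $j$,
$$
\nu(D(y,t_{j+1}))\ll(t_{j+1}/t_j)^{s(1-\eps)}\,\nu(D(y,t_j)).
$$
Multiply these inequalities, noting that $j=o(\log(1/t_j))$. The lower local
dimension of $\nu$ is then at least $s(1-\eps)/(1+\eps)$ almost everywhere. Letting
$\eps\to0$ and $s\to1/H$ completes the proof of (1).

\subsection{Zero area at the edge of the critical strip}

It remains to prove (3) for $H=\frac12$. Now $\kappa<\frac12$, so the integral $S(g)$
converges locally uniformly. Thus $B$ is jointly continuous, and $|B(g,x)|\ll M(g)$
for $x\in[0,1]$. Let $\sA(g)$ be the area of $B(g,[0,1])$. It is upper
semicontinuous, and it is bounded by a multiple of the integrable function $M^2$.

Cut $[0,1]$ into $N$ equal parts. Since $2H=1$, the relation (\ref{ss}) gives
$$
\sA(g)\le\frac1N\sum_{j=0}^{N-1}\sA(ga_{1/N}n_j).
$$
The two sides have the same mean, so they are equal almost everywhere. By the
mean ergodic theorem for $n_1$, and the invariance of $\PP$ under $a_{1/N}$, the right
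side tends to $\EE\sA$ in $L^1$. Hence $\sA=\EE\sA$ almost everywhere.

On the other hand, $F$ is bounded, so
$$
B(a_R,x)=R^{-1/2}\big(F(Rx)-F(0)\big)\to0\qquad\mbox{uniformly as }R\to\infty .
$$
By semicontinuity, for each $\eps>0$ we have $\sA<\eps$ on a nonempty open set.
Therefore $\sA=0$ almost everywhere.

To pass to $F$, cover a period by $\lceil1/(vr)\rceil$ consecutive intervals of length
$vr$, starting at a uniform point. The image of $[x,x+vr]$ has area
$vr\,\sA(n_xa_{vr})$. Averaging over $v\in[\frac12,1]$ and using Lemma \ref{leH}(1), we get
$$
|F([0,1])|\ll\int_{1/2}^1\int_0^1\sA(n_xa_{vr})\,dx\,dv\ll\EE\sup_{|h|\le r}\sA(gm_h).
$$
As $r\to0$ the supremum decreases to $\sA(g)$, and it is $O(M^2)$. By dominated
convergence the right side tends to $\EE\sA=0$. This completes the proof of
Theorem \ref{thPC}. $~~~\Box$

\end{document}
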